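\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\dsds}{\sqrt{-1}\partial s\wedge\overline{\partial}s}
\newcommand{\heat}{\left(\frac{\partial}{\partial t}-\Delta_\omega\right)}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Characterisation of Singularity Type]{Characterisation of Singularity Type for Complete K\"ahler-Ricci Flows}
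\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E30; Secondary 32Q15, 32W20}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition on the initial data for a complete K\"ahler-Ricci flow to satisfy the Type III bound $|\Rm|\leq C/t$. The complex manifold is arbitrary, the initial data may be a closed positive current, and no curvature bound is assumed. Using the criterion, we show that convex potentials in $\CC^n$ generate flows with $|\Rm|\leq C(n)/t$. We also show that for $n\geq2$, the flow of a general hypersurface of degree $d$ in $\CC^{n+1}$ is Type III if and only if $d=1$ or $d\geq n+2$.
\end{abstract}

\maketitle

\section{Introduction}

The K\"ahler-Ricci flow is used both to smooth singular K\"ahler metrics and to study the large-scale geometry of complex manifolds. In either role, the main step is usually to bound the curvature at time $t$ by a multiple of $1/t$. This is the bound that survives parabolic rescaling, so it gives control of the limits as $t\to0$ and as $t\to\infty$.

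Let $M$ be a connected complex manifold of dimension $n$, and let $\omega_0$ be a closed positive $(1,1)$-current on $M$. By a \emph{complete flow} starting from $\omega_0$, we mean a smooth family of complete K\"ahler metrics $\omega(t)$, $0<t<T$, with
\begin{equation}\label{krf}
\left\lbrace\begin{aligned}
\frac{\partial}{\partial t}\omega(t)&=-\Ric(\omega(t)),\\
\omega(t)&\to\omega_0\quad\text{as currents, as }t\to0.
\end{aligned}\right.
\end{equation}
We use the terminology of Hamilton \cite{Ha}.

\begin{defn}
A complete flow with $T=\infty$ is of Type III if
\[
\sup_{M\times(0,\infty)}t\,|\Rm(\omega(t))|_{\omega(t)}<\infty.
\]
It is of Type IIb if this supremum is infinite, but the curvature is bounded on bounded time intervals.
\end{defn}

When $M$ is compact and $\omega_0$ is a smooth metric, the type depends only on $M$. This was conjectured by Tosatti \cite{To}, proved by Y. Zhang \cite{Zh} when $K_M$ is semi-ample, and proved by Wondo and Z. Zhang \cite{WZ} in general; see also \cite{ToZ}. Outside this setting, the initial data matters. On $\CC$, the flat metric is Type III and the cigar is Type IIb. At the initial time, Topping and Yin \cite{TY} showed that the flow which contracts a hyperbolic cusp has curvature of order $t^{-2}$. This raises the following problem.

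\begin{prob}\label{prob}
Characterise the initial data $\omega_0$ for which the flow satisfies $|\Rm|\leq C/t$.
\end{prob}

A number of sufficient conditions are known. They include non-negative bisectional curvature with quadratic average decay \cite{Sh2,NT}, the almost Euclidean hypotheses of Perelman's pseudolocality theorem \cite{Pe}, and uniform equivalence to a suitable metric of bounded curvature \cite{CLT,CL}. Expanding solitons coming out of K\"ahler cones give further examples \cite{CD}. To our knowledge, no condition that is both necessary and sufficient has been given.

The corresponding question for the existence time has a cohomological answer. By Tian and Z. Zhang \cite{TZ}, a compact flow exists as long as $[\omega_0]-2\pi tc_1(M)$ is a K\"ahler class. Lott and Z. Zhang \cite{LZ} proved a version for complete metrics of bounded curvature. We show that the bound $C/t$ holds exactly when this positivity is uniform in charts adapted to $\omega_0/t$.

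Let $B_r\subset\CC^n$ be the ball of radius $r$ about the origin, $B=B_1$, and $\beta=\ddb|\zeta|^2$. For a continuous Hermitian metric $h$, viewed as a $(1,1)$-form, $\Ric(h)$ denotes the current $-\ddb\log\det h$.

\begin{defn}\label{reg}
Let $t>0$ and $\Lambda\geq1$. We say that $\omega_0$ is \emph{$\Lambda$-regular at scale $t$} if there is a continuous Hermitian metric $h$ on $M$ with the following properties.
\begin{enumerate}
\item[(i)] For every $x\in M$, there are a holomorphic map $F:B\to M$ with $F(0)=x$ and a plurisubharmonic function $\psi$ on $B$ such that
\[
\Lambda^{-1}\beta\leq F^*h\leq\Lambda\beta,\qquad t^{-1}F^*\omega_0=\ddb\psi,\qquad|\psi|\leq\Lambda.
\]
\item[(ii)] There is a measurable function $b$ on $M$ with $|b|\leq\Lambda$ such that, as currents,
\[
t^{-1}\omega_0-\Ric(h)+\ddb b\geq\Lambda^{-1}h.
\]
\end{enumerate}
\end{defn}

The maps $F$ need not be injective, $h$ need not be K\"ahler, and no derivative of $h$ is assumed bounded. Our main result answers Problem \ref{prob}.

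\begin{thm}\label{T1}
Let $\omega(t)$, $0<t<T\leq\infty$, be a complete flow starting from $\omega_0$. The following are equivalent.
\begin{enumerate}
\item There is $K>0$ such that $|\Rm(\omega(t))|_{\omega(t)}\leq K/t$ on $M\times(0,T)$.
\item There is $\Lambda\geq1$ such that $\omega_0$ is $\Lambda$-regular at every scale $t\in(0,T)$.
\end{enumerate}
Each of $K$ and $\Lambda$ can be bounded in terms of the other and $n$. Any metric $h_t$ which satisfies Definition \ref{reg} at scale $t$ obeys
\begin{equation}\label{equiv}
C^{-1}t\,h_t\leq\omega(t)\leq C\,t\,h_t,\qquad C=C(n,\Lambda).
\end{equation}
If $\omega_0$ is $\Lambda$-regular at every scale $t>0$, then the flow extends to a Type III flow on $(0,\infty)$.
\end{thm}

\begin{rem}
No relation between the metrics $h_t$ at different scales is required. Indeed, the estimate at time $t$ uses only the scale $t$; see Proposition \ref{single}. The theorem does presuppose a complete flow for a short time, such as those given by \cite{Sh1,GZ}.
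\end{rem}

We then determine the singularity type for two classes of initial data. For a convex function $f$ on a convex domain $G\subset\CC^n$ and $x\in G$, set
\[
N_x(v)=\frac1{2\pi}\int_0^{2\pi}f(x+e^{\sqrt{-1}\theta}v)\,d\theta-f(x),\qquad
S_t(x)=\{v\in\CC^n: N_x(v)\leq t\},
\]
where $N_x(v)=\infty$ if the circle is not contained in $G$.

\begin{thm}\label{T2}
Let $f$ be a convex function on a convex domain $G\subset\CC^n$. Suppose that $G$ contains no complex line on which $f$ is affine. Then there is a complete flow on $G\times(0,\infty)$ starting from $\ddb f$ such that
\[
|\Rm(\omega(t))|_{\omega(t)}\leq\frac Ct,\qquad
C^{-1}S_t(x)\subset\{v\in T_xG:|v|^2_{\omega(t)}\leq t\}\subset C\,S_t(x),
\]
where $C$ depends only on $n$.
\end{thm}

There is no assumption of smoothness, strict convexity or growth on $f$. When $f=0$, the theorem gives the bounded curvature of the K\"ahler-Einstein metric of a convex domain, which is known from \cite{Fr,Ye,KZ}. When $f$ depends only on $\operatorname{Re}z$, the flow reduces to a spacelike mean curvature flow, for which universal estimates were obtained in \cite{LL}.

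\begin{thm}\label{T3}
Let $n\geq2$, and let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d$ which is transverse to the hyperplane at infinity. Let $\omega_0$ be the restriction of the Euclidean metric to $M=X\cap\CC^{n+1}$. Then the flow starting from $\omega_0$ exists for all time. It is Type III if $d=1$ or $d\geq n+2$, and Type IIb if $2\leq d\leq n+1$.
\end{thm}

The proof of Theorem \ref{T1} combines the parabolic Schwarz lemma \cite{ST} with a bound on a relative potential. This combination is used in \cite{Zh,WZ} with a Type III flow as the reference, and in \cite{CL} with a fixed metric of bounded curvature. Here the reference is a single continuous metric, and there is no bound on the trace at the initial time. We compensate by finding a quantity whose evolution has an exponential absorption term, so that the localisation argument of B.-L. Chen \cite{Ch} applies.

The paper is organised as follows. Section 2 contains a maximum principle and the local estimates that we need. In Section 3, we reduce the flow to a Monge-Amp\`ere equation in each chart, bound the potential, and prove Theorem \ref{T1}. Theorems \ref{T2} and \ref{T3} are proved in Sections 4 and 5. Section 6 treats comparable initial data and metrics with cone singularities.

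\section{Preliminary Results}

\subsection{A Maximum Principle for Complete Flows}
The following lemma is the argument of \cite{Ch}, written for semicontinuous functions. We say that a smooth function $q$ \emph{touches $Q$ from above} at $(y,t)$ if $q(y,t)=Q(y,t)$ and $q\geq Q$ at all nearby points $(y',t')$ with $t'\leq t$.

\begin{lem}\label{mp}
Let $\omega(t)$, $t\in[t_0,t_1]$, be complete metrics evolving by the K\"ahler-Ricci flow. Let $m\geq0$, and let $Q:M\times[t_0,t_1]\to\RR$ be upper semicontinuous. Suppose that
\[
\heat q\leq-q^2
\]
at every point with $t>t_0$ and $Q>m$ where a smooth function $q$ touches $Q$ from above. Then $Q\leq\max\{m,(t-t_0)^{-1}\}$.
\end{lem}

\begin{proof}
It suffices to prove the bound at $t=t_1$. Fix $p\in M$, and let $d_t$ be the distance from $p$ at time $t$. By \cite[Lemma 8.3]{Pe}, we have $(\partial_t-\Delta_\omega)d_t\geq-C_p$ in the barrier sense where $d_t\geq1$. The constant $C_p$ depends only on the flow near $p$.

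Let $\xi\geq0$ be smooth and non-increasing, with $\xi=1$ on $[0,1]$ and $\xi=0$ on $[2,\infty)$. For $r\geq1$, the function $\eta=\xi(d_t/r)^2$ has compact support by completeness. After enlarging $C_p$,
\[
\heat\eta+\frac{2|\partial\eta|^2}{\eta}\leq\frac{C_p}r\qquad\text{where }\eta>0.
\]
Suppose that $(t-t_0)\eta Q$ has a positive maximum $H$. By Calabi's trick, we may treat $\eta$ as smooth near the maximum point. If $Q\leq m$ there, then $H\leq m(t_1-t_0)$. Otherwise, we apply the hypothesis to $q=H/((t-t_0)\eta)$ and find
\[
q^2\leq\frac q{t-t_0}+\frac{C_p\,q}{r\eta}.
\]
Thus $H\leq1+C_p(t_1-t_0)/r$. The lemma follows on letting $r\to\infty$.
\end{proof}

The scalar curvature $R=\tr_\omega\Ric(\omega)$ satisfies $(\partial_t-\Delta_\omega)R\geq R^2/n$. Taking $Q=-R/n$ and $t_0\to0$ gives Chen's bound
\begin{equation}\label{chen}
R\geq-\frac nt,\qquad\text{that is,}\qquad t^{-n}\omega(t)^n\text{ is non-increasing,}
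\end{equation}
on every complete flow.

\subsection{Local Estimates}
We quote two known results.

\begin{prop}[Sherman-Weinkove \cite{SW}]\label{SW}
Suppose that $\omega(t)$ solves the K\"ahler-Ricci flow on $B\times[\frac12,1]$ with $A^{-1}\beta\leq\omega(t)\leq A\beta$. Then each derivative of $\omega(t)$ is bounded on $B_{1/2}\times[\frac34,1]$ in terms of $n$, $A$ and its order.
\end{prop}

\begin{prop}[Wu-Yau {\cite[Theorem 9]{WY}}]\label{WY}
Let $(M,h)$ be a complete K\"ahler manifold with $|\nabla^k\Rm|\leq C_k$ for all $k\geq0$. Then every $x\in M$ is the centre $F(0)$ of a holomorphic map $F:B\to M$ with $C^{-1}\beta\leq F^*h\leq C\beta$. The constant $C$ depends only on $n$ and the $C_k$.
\end{prop}

The next lemma will be used to produce the potentials in Definition \ref{reg}(i).

\begin{lem}\label{pot}
Let $\Theta$ be a closed $(1,1)$-current on $B$ with $0\leq\Theta\leq\ddb\psi$, where $|\psi|\leq\Lambda$. Then $\Theta$ has a potential on $B_{1/2}$ which is bounded by $C(n)\Lambda$.
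\end{lem}

\begin{proof}
The mass of $\Theta$ on $B_{7/8}$ is at most $C\Lambda$. By the local $\partial\overline\partial$-lemma, $\Theta$ has a potential $\psi_1$ on $B_{3/4}$ with $L^1$ norm at most $C\Lambda$. Both $\psi_1$ and $\psi-\psi_1$ agree almost everywhere with plurisubharmonic functions. By the mean value inequality, both are bounded above by $C\Lambda$ on $B_{1/2}$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Most of this section is devoted to an estimate at a single scale.

\begin{prop}\label{single}
Let $\omega$ be a complete flow on $(0,T)$ starting from $\omega_0$. Suppose that $\omega_0$ is $\Lambda$-regular at one scale $t<T$, with metric $h$. Then
\[
C^{-1}t\,h\leq\omega(t)\leq C\,t\,h,\qquad|\Rm(\omega(t))|_{\omega(t)}\leq C/t,
\]
where $C=C(n,\Lambda)$.
\end{prop}

By parabolic rescaling, we may assume that the scale is $1$. Until the proposition is proved, $t$ ranges over $(0,1]$, and constants depend only on $n$ and $\Lambda$.

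\subsection{Reduction to a Monge-Amp\`ere Equation}
Let $F$ and $\psi$ be as in Definition \ref{reg}(i). Choose a potential for $F^*\omega(1)$ on $B$ and integrate in time. This gives a smooth function $\varphi$ on $B\times(0,1]$ with
\begin{equation}\label{MA}
F^*\omega(t)=\ddb\varphi,\qquad\frac{\partial\varphi}{\partial t}=\log\frac{(\ddb\varphi)^n}{\beta^n}.
\end{equation}
By \eqref{chen},
\begin{equation}\label{mono}
\dot\varphi(t')\geq\dot\varphi(t)+n\log(t'/t)\qquad\text{for }0<t'\leq t.
\end{equation}
So on each relatively compact subset of $B$, the function $\varphi+A_0t-nt\log t$ increases with $t$ for a suitable constant $A_0$. Hence $\varphi(t)$ converges pointwise as $t\to0$, and its limit $\varphi(0)$ is either plurisubharmonic or identically $-\infty$.

\subsection{Potential Estimates}
The next lemma uses only part (i) of Definition \ref{reg}.

\begin{lem}\label{upper}
We can choose $\varphi$ so that $\varphi(0)=\psi$. With this choice, $\varphi\leq C$ at the origin for all $t\in(0,1]$. Consequently,
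\begin{equation}\label{vol}
\omega(t)^n\leq Ch^n\qquad\text{on }M\times[\tfrac12,1].
\end{equation}
\end{lem}

\begin{proof}
Let $r=3/4$ and
\[
V=-(n+1)\log(r^2-|\zeta|^2)+\log\big((n+1)^nr^2\big).
\]
Then $(\ddb V)^n=e^V\beta^n$ on $B_r$. The function $W=tV+nt\log t-nt$ therefore solves the Monge-Amp\`ere equation in \eqref{MA}. It is bounded below, and for $t>0$ it tends to $+\infty$ at $\partial B_r$. The maximum principle on $B_r\times[\varepsilon,1]$ gives
\begin{equation}\label{barrier}
\varphi\leq W+\sup_{B_r}\varphi(\varepsilon)+C.
\end{equation}
Letting $\varepsilon\to0$ shows that $\varphi(0)\not\equiv-\infty$. Thus $\varphi(t)\to\varphi(0)$ in $L^1_{\rm loc}$, and $\ddb\varphi(0)=F^*\omega_0$. After adding a time-independent pluriharmonic function to $\varphi$, we have $\varphi(0)=\psi$. Hartogs' lemma and \eqref{barrier} now give $\varphi\leq C$ at the origin.

Integrating \eqref{mono} in $t'$ gives $t\dot\varphi\leq\varphi-\psi+nt$. Hence $\dot\varphi\leq C$ at the origin for $t\geq1/2$. Since every point of $M$ is the centre of a chart, \eqref{vol} follows.
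\end{proof}

We now use part (ii). In each chart, the function
\[
\chi=\psi+\log\frac{F^*h^n}{\beta^n}+b\circ F
\]
satisfies $\ddb\chi\geq\Lambda^{-1}F^*h$. We change $b$ on a null set so that $\chi$ is plurisubharmonic. This does not depend on the chart. It also preserves $|b|\leq\Lambda$, since a plurisubharmonic function is the limit of its averages over small balls. Define a function on $M\times(0,1]$ by
\[
u=\int_0^t\log\frac{\omega(t')^n}{h^n}\,dt'-tb.
\]

\begin{lem}\label{ulem}
The function $-u$ is upper semicontinuous, and
\begin{align}
\ddb(-u)&\geq t\Lambda^{-1}h-\omega,\label{u1}\\
-\dot u&\leq n\log(1+\tr_\omega h)+\Lambda,\label{u2}\\
-C\leq-u&\leq n\log(1+\tr_\omega h)+C.\label{u3}
\end{align}
\end{lem}

\begin{proof}
In a chart, we have
\[
-u\circ F=(1-t)\psi+t\chi-\varphi.
\]
This gives the semicontinuity and \eqref{u1}. Together with Lemma \ref{upper}, it also gives the lower bound in \eqref{u3}. Since $-\dot u=\log(h^n/\omega^n)+b$, the arithmetic-geometric mean inequality gives \eqref{u2}. Finally, integrating \eqref{mono} shows that $-u\leq-t\dot u+nt$, which gives the upper bound in \eqref{u3}.
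\end{proof}

\subsection{Metric Equivalence}

\begin{proof}[Proof of Proposition \ref{single}]
As $h$ is only continuous, we first replace $\tr_\omega h$ by a quantity to which the Schwarz lemma applies.

By path lifting, the image of $\overline B_{1/2}$ under a chart centred at $x$ contains an $h$-ball of fixed radius about $x$. Hence $h$ is complete. Let $\mathcal F$ be the family of all holomorphic maps $F:B\to M$ with $\Lambda^{-1}\beta\leq F^*h\leq\Lambda\beta$, and set
\[
\tau(y,t)=\sup\left\{(1-|\zeta|^2)\,(\tr_{F^*\omega(t)}\beta)(\zeta)\;:\;F\in\mathcal F,\ F(\zeta)=y\right\}.
\]
Using a chart centred at $y$ for the lower bound, we have
\begin{equation}\label{tau}
\Lambda^{-1}\tr_\omega h\leq\tau\leq\Lambda\tr_\omega h.
\end{equation}
In particular, only points with $1-|\zeta|^2\geq\Lambda^{-2}$ matter in the supremum. By the Arzel\`a-Ascoli theorem, the supremum is attained and $\tau$ is upper semicontinuous.

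On $M\times[\frac14,1]$, we consider
\[
Q=\log\tau-Au,\qquad A=4\Lambda(\Lambda^5+2).
\]
Suppose that $q$ touches $Q$ from above at $(y,t)$. Choose a pair $(F,\zeta)$ which attains $\tau(y,t)$. Through a local inverse of $F$, the expression $(1-|\zeta|^2)\tr_{F^*\omega}\beta$ defines a smooth function $\tau_F\leq\tau$ near $(y,t)$, with equality at $(y,t)$. Since $\beta$ is flat, the parabolic Schwarz lemma \cite{ST} gives $(\partial_t-\Delta_{F^*\omega})\log\tr_{F^*\omega}\beta\leq0$. Therefore, at $(y,t)$,
\begin{equation}\label{schwarz}
\heat\log\tau_F\leq\frac{\tr_{F^*\omega}\beta}{(1-|\zeta|^2)^2}\leq\Lambda^5\tr_\omega h.
\end{equation}

The smooth function $q_1=(q-\log\tau_F)/A$ touches $-u$ from above at $(y,t)$. The right side of \eqref{u1} is continuous, so the sub-mean value inequality gives $\ddb q_1\geq t\Lambda^{-1}h-\omega$ at this point. Since $u(y,\cdot)$ is smooth, we also have $\dot q_1\leq-\dot u$ there. Combining these with \eqref{u2} and \eqref{schwarz}, we obtain
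\begin{align*}
\heat q&\leq\left(\Lambda^5-\frac A{4\Lambda}\right)\tr_\omega h+An\log(1+\tr_\omega h)+C\\
&\leq-\tr_\omega h+C.
\end{align*}
On the other hand, \eqref{u3} and \eqref{tau} give
\[
Q\leq(1+An)\log(1+\tr_\omega h)+C.
\]
So there is $m=m(n,\Lambda)$ such that $-\tr_\omega h+C\leq-Q^2$ wherever $Q>m$. Lemma \ref{mp} yields $Q\leq C$ on $M\times[\frac12,1]$. Since $u\leq C$, we get $\tr_\omega h\leq C$, and with \eqref{vol} this gives
\[
C^{-1}h\leq\omega(t)\leq Ch\qquad\text{for }t\in[\tfrac12,1].
\]
The curvature bound follows by applying Proposition \ref{SW} to $F^*\omega(t)$ in each chart.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

\begin{proof}
Proposition \ref{single} shows that (2) implies (1) and \eqref{equiv}. By \cite{Sh1}, a complete flow whose curvature is bounded near a finite time $T$ extends beyond $T$. Together with Proposition \ref{single}, this proves the last assertion of the theorem.

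Now assume (1). Fix $t<T$, and put
\[
h=\frac{\omega(t)}t,\qquad b=\frac1t\int_0^t\log\frac{\omega(t')^n}{\omega(t)^n}\,dt'.
\]
By the scalar curvature bound, the integrand is at most $C\log(t/t')$ in absolute value. Hence the integral converges uniformly, and
\begin{equation}\label{bbound}
|b|\leq C(n,K).
\end{equation}
Integrating \eqref{krf} gives $\omega(t)-\omega_0=-t\Ric(\omega(t))+t\ddb b$, that is,
\begin{equation}\label{ident}
t^{-1}\omega_0-\Ric(h)+\ddb b=h.
\end{equation}
This is (ii). Shi's estimates \cite{Sh1} bound every derivative of $\Rm(h)$ in terms of $n$, $K$ and its order. So Proposition \ref{WY} provides charts with $C^{-1}\beta\leq F^*h\leq C\beta$. By Lemma \ref{pot}, $F^*h$ has a bounded potential $\psi_1$ on $B_{1/2}$. By \eqref{ident},
\[
\psi_1-\log\frac{F^*h^n}{\beta^n}-b\circ F
\]
is a bounded potential for $t^{-1}F^*\omega_0$. Replacing $F(\zeta)$ by $F(\zeta/2)$ gives (i).
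\end{proof}

\section{Proof of Theorem \ref{T2}}

In this section, constants depend only on $n$ unless stated otherwise.

\subsection{Affine Charts}
The function $N_x$ is convex, invariant under rotation, and zero at the origin. So $S_t(x)$ is a convex circled neighbourhood of $0$, and
\begin{equation}\label{scaleS}
\min\{1,t\}\,S_1(x)\subset S_t(x)\subset\max\{1,t\}\,S_1(x).
\end{equation}
These sets are bounded, locally uniformly in $x$. Otherwise, a limit would give a line $x+\CC v\subset G$ with $N_x=0$ on $\CC v$, and $f$ would be affine on it.

Replacing $f$ by $f/t$, we work at scale $1$ and write $S=S_1$. We normalise as in Frankel's work on convex domains \cite{Fr}. By John's theorem, $\overline{S(x)}$ contains a unique ellipsoid $E$ of largest volume, and $S(x)\subset\sqrt{2n}\,E$. By uniqueness, $E$ is circled, so it is the unit ball of a Hermitian form $h_x$. We say that $f$ is \emph{normalised at $x$} if
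\[
x=0,\qquad E=\overline B,\qquad f\geq f(0)=0.
\]
This can be arranged by a complex affine change of coordinates and by subtracting a real affine function from $f$.

\begin{lem}\label{affine}
If $f$ is normalised at $x$, then $0\leq f\leq3$ on $B_{1/2}$, and
\[
B_{1/12}\subset S(y)\subset7\sqrt{2n}\;\overline B\qquad\text{for all }y\in B_{1/4}.
\]
\end{lem}

\begin{proof}
Let $v\in B$. On the disc spanned by $v$, the function $f$ is non-negative and subharmonic. Its Poisson integral gives $f(v/2)\leq3N_0(v)\leq3$. Thus $N_y\leq3$ on $B_{1/4}$, and the first inclusion follows from the convexity of $N_y$. If $v\in S(y)$, then convexity of $f$ gives
\[
N_0(v/2)\leq\tfrac12\big(N_y(v)+f(y)+f(-y)\big)\leq\tfrac72.
\]
Hence $v/7\in S(0)$.
\end{proof}

In particular, the Finsler metric on $G$ with unit balls $S(x)$ is complete.

\begin{prop}\label{convexreg}
Suppose in addition that $G=\CC^n$ and $f$ is smooth. Then $\ddb f$ is $\Lambda(n)$-regular at scale $1$, with the metric $h$ above.
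\end{prop}

\begin{proof}
The convex bodies $S(x)$ depend continuously on $x$, and so do their John ellipsoids. By Lemma \ref{affine}, the map $F(\zeta)=\zeta/4$ in normalised coordinates satisfies (i).

For (ii), consider tuples $\ell=(\ell_0,\dots,\ell_n)$ of real affine functions with $\ell_j\leq f$ and
\[
J_\ell=\det(\partial\ell_1-\partial\ell_0,\dots,\partial\ell_n-\partial\ell_0)\neq0.
\]
Define
\[
\chi_\ell=\frac12\log\sum_{j=0}^ne^{\ell_j}+\frac1{2n+2}\sum_{j=0}^n\ell_j+\log|J_\ell|^2,\qquad\chi=\sup_\ell\chi_\ell,
\]
and let $b=\chi-f-\log(h^n/\beta^n)$. The function $b$ is unchanged by normalisation, and
\[
\ddb f-\Ric(h)+\ddb b=\ddb\chi.
\]
It therefore suffices to show that $|\chi|\leq C$ and $\ddb\chi\geq C^{-1}\beta$ on $B_{1/4}$ when $f$ is normalised.

We begin with the upper bound. Let $y\in B_{1/4}$, $a_j=f(y)-\ell_j(y)\geq0$ and $a=\sum_ja_j$. Since $\ell_j\leq3$ on $B_{1/2}$ and $\ell_j(y)\geq-a_j$, we have $|d\ell_j|\leq4(3+a_j)$. Hence
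\begin{equation}\label{chil}
\chi_\ell(y)\leq C-\frac a{2n+2}+\log|J_\ell|^2\leq C-\frac a{2n+2}+2n\log(3+a).
\end{equation}
In particular, $\chi\leq C$ on $B_{1/4}$.

For the lower bound, let $v$ be a unit vector. Since $S(0)\subset\sqrt{2n}\,\overline B$, there is $w\in\CC v$ with $|w|\leq2\sqrt{2n}$ and $f(w)=1$. Let $l$ be the affine function tangent to $f$ at $w$, and put $l_v=l/(1-l(0))$. As $l(0)\leq0\leq f$, we have
\[
l_v\leq f,\qquad -1\leq l_v(0)\leq0,\qquad l_v(w)-l_v(0)=1.
\]
Thus $|dl_v|\leq16$ and $|\partial l_v(v)|\geq C^{-1}$. Take $\ell_0=0$. Inductively, take $\ell_j=l_{v_j}$, where $v_j$ is a unit vector annihilated by $\partial\ell_1,\dots,\partial\ell_{j-1}$. Each $\partial\ell_j$ has distance at least $C^{-1}$ from the span of the previous ones, so $|J_\ell|\geq C^{-1}$. Hence $\chi\geq-C_1$ on $B_{1/4}$, for some $C_1=C_1(n)$.

On $B_{1/4}$, we may now restrict the supremum to those $\ell$ with $\chi_\ell\geq-C_1-1$ at some point of $B_{1/4}$. For such tuples, \eqref{chil} bounds the coefficients of each $\ell_j$, and gives $|J_\ell|\geq C^{-1}$. With $p_j=e^{\ell_j}/\sum_ke^{\ell_k}$, we obtain
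\[
\ddb\chi_\ell=\frac12\sum_{j<k}p_jp_k\sqrt{-1}\partial(\ell_j-\ell_k)\wedge\overline\partial(\ell_j-\ell_k)\geq C^{-1}\beta
\]
on $B_{1/4}$. These functions are uniformly Lipschitz, so their supremum $\chi$ satisfies the same inequality.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

\begin{proof}
Mollify the function $\inf_{y\in G}(f(y)+j|z-y|^2)$ with a radial kernel at scale $j^{-2}$, and add $|z|^2/j$. This gives a smooth, uniformly convex function $f_j$ on $\CC^n$ whose derivatives of order at least two are bounded. The $f_j$ are locally uniformly bounded below. They converge to $f$ locally uniformly on $G$, and to $+\infty$ locally uniformly outside $\overline G$.

The metric $\ddb f_j$ is complete with bounded curvature, so it starts a complete flow $\omega_j(t)$ by \cite{Sh1}. Apply Proposition \ref{convexreg} to $f_j/t$ for every $t>0$. By Theorem \ref{T1}, $\omega_j$ exists for all time and satisfies the conclusions of Theorem \ref{T2}, with the sets $S^j_t(x)$ defined by $f_j$.

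Fix $t>0$ and a compact set $Z\subset G$. We claim that for large $j$,
\begin{equation}\label{Sj}
\tfrac12S_t(x)\subset S^j_t(x)\subset3S_t(x)\qquad\text{for all }x\in Z.
\end{equation}
For $v\in\frac12S_t(x)$, we have $N_x(v)\leq t/2$, and the circles involved lie in a fixed compact subset of $G$. This gives the first inclusion. Suppose that the second fails. After shrinking the offending vectors and passing to a subsequence, there are $x_j\to x$ and $v_j\to v$ with $v_j\in S_t^j(x_j)\setminus3S_t(x_j)$. By Fatou's lemma, the circle $x+e^{\sqrt{-1}\theta}v$ lies in $\overline G$. So the circle for $v/3$ lies in $G$, and $N_{x_j}(v_j/3)\leq t/3+o(1)$. This is a contradiction.

By \eqref{scaleS} and \eqref{Sj}, for large $j$ we have
\[
C_Z^{-1}\min\{t,t^{-1}\}\,\beta\leq\omega_j(t)\leq C_Z\max\{t,t^{-1}\}\,\beta\qquad\text{on }Z\times(0,\infty).
\]
By Proposition \ref{SW}, a subsequence converges smoothly to a flow $\omega(t)$ on $G\times(0,\infty)$. The curvature bound passes to the limit. So does the description of the unit balls, by \eqref{Sj}, and it shows that $\omega(t)$ is complete. Finally,
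\[
\omega_j(t)=\ddb\left(f_j+\int_0^t\log\frac{\omega_j(t')^n}{\beta^n}\,dt'\right).
\]
On $Z$, the integral is $O(t|\log t|)$ as $t\to0$, uniformly in $j$. Hence $\omega(t)\to\ddb f$.
\end{proof}

\section{Proof of Theorem \ref{T3}}

We start in a more general setting. Let $X\subset\PP^N$ be smooth of dimension $n$ and transverse to the hyperplane at infinity. Let $D$ be their intersection, and let $M=X\setminus D\subset\CC^N$. Put
\[
s=\log(1+|z|^2),\qquad\alpha=\ddb s,\qquad\omega_0=\ddb e^s=e^s(\alpha+\dsds).
\]
The form $\alpha$ is the Fubini-Study metric of $X$. We write $t=e^L$ with $L\geq0$. Constants may depend on $X$ but not on $L$, and $\approx$ denotes equivalence up to such constants.

\subsection{Charts at Large Scales}
Define $k(s)=1+e^{s-L}$ and
\[
m(s)=\begin{cases}(1+s)^{-2}+(1+L-s)^{-2},&0\leq s\leq L,\\ m(L)\,e^{s-L},&s\geq L,\end{cases}
\]
and let
\[
h_t=k(s)\,\alpha+m(s)\,\dsds.
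\]
In the region $1\ll s\leq L$, this is a collar metric of the kind used by Tian \cite{Ti} for degenerating K\"ahler-Einstein manifolds.

\begin{lem}\label{charts}
The metric $h_t$ satisfies Definition \ref{reg}(i) at scale $t$, with $\Lambda$ independent of $t\geq1$.
\end{lem}

\begin{proof}
From the definitions,
\begin{equation}\label{km}
ke^{-s}+e^{s-L}\leq Cm,\qquad m\leq Ck,\qquad|(\log m)'|+|(\log k)'|\leq C\sqrt m.
\end{equation}
On a fixed compact subset of $M$ we have $h_t\approx\alpha$, and we use fixed coordinate balls. Near $D$, take finitely many coordinate systems $(x_1,x')$ with $D=\{x_1=0\}$. In each of them $s+\log|x_1|^2$ is smooth, so \eqref{km} gives
\begin{equation}\label{model}
h_t\approx m(s)\frac{|dx_1|^2}{|x_1|^2}+k(s)|dx'|^2.
\end{equation}
For a point $x$ close to $D$ and a small fixed $\varepsilon>0$, let
\[
F(\zeta)=\left(x_1\exp\big(\varepsilon\zeta_1/\sqrt m\big),\ x'+\varepsilon\zeta'/\sqrt k\right),
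\]
with $m$ and $k$ evaluated at $x$. Since $m^{-1/2}\leq1+s$, the image stays in the coordinate neighbourhood. On the image, $s$ varies by at most $C\varepsilon/\sqrt m$. So $m$ and $k$ vary by bounded factors, by \eqref{km}, and $F^*h_t\approx\beta$. Finally, $\omega_0/t\leq Ch_t$ by \eqref{km}, and Lemma \ref{pot} gives a bounded potential on $B_{1/2}$.
\end{proof}

For $L=0$, we have $h_1\approx\omega_0$. The charts are then holomorphic maps to $\CC^N$ with $F^*\omega_0\approx\beta$, so the Cauchy estimates show that $\omega_0$ has bounded curvature. Hence it starts a complete flow of bounded curvature. Since $\Ric(\omega_0)\leq0$, the choice $h=\omega_0$, $b=0$ shows that $\omega_0$ is $C(t+t^{-1})$-regular at each scale $t>0$. By Proposition \ref{single}, the flow exists for all time, with bounded curvature on bounded time intervals.

\subsection{The Type III Case}

\begin{prop}\label{ample}
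If $K_X+D$ is ample, then the flow starting from $\omega_0$ is Type III, and $\omega(t)\approx t\,h_t$ for $t\geq1$.
\end{prop}

\begin{proof}
Choose a smooth volume form $\Omega_X$ on $X$ such that $\gamma=\alpha-\Ric(\Omega_X)$ is K\"ahler. Fix $A\geq2$ with $A\gamma\geq4\alpha$, and define
\[
a(s)=\begin{cases}2\log\dfrac{A+L}{(A+s)(A+L-s)},&0\leq s\leq L,\\[2mm] a(L)+n(s-L),&s\geq L.\end{cases}
\]
This function is convex, with $a'\geq-2/A$, and $a''\geq C^{-1}m$ on $(0,L)$. Moreover, $e^a\approx mk^{n-1}$. By \eqref{model}, the function $b$ defined by $e^bh_t^n=e^{a(s)+s}\Omega_X$ is uniformly bounded. We compute
\begin{align*}
t^{-1}\omega_0-\Ric(h_t)+\ddb b&=\gamma+\ddb\big(e^{s-L}+a(s)\big)\\
&\geq\tfrac12\gamma+e^{s-L}\alpha+C^{-1}m\,\dsds\\
&\geq C^{-1}h_t.
\end{align*}
This is (ii). The result follows from Lemma \ref{charts} and Proposition \ref{single}.
\end{proof}

For a hypersurface of degree $d$, we have $K_X+D=\mathcal O_X(d-n-1)$. So Proposition \ref{ample} covers $d\geq n+2$. When $d=1$, the flow is flat.

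\subsection{The Type IIb Case}
Now let $M=\{P=0\}\subset\CC^{n+1}$, with $n\geq2$ and $2\leq d\leq n+1$. Suppose, for a contradiction, that the flow is Type III. Then the metrics $\widehat\omega_t=\omega(t)/t$ have uniformly bounded curvature. From now on, constants may depend on this bound.

\begin{lem}\label{shrink}
As $t\to\infty$, $\tr_{\omega_0}\widehat\omega_t\to0$ uniformly on compact subsets of $M$.
\end{lem}

\begin{proof}
Let $\kappa=n+1-d\in[0,n-1]$. The volume form $\Omega=\omega_0^n/|dP|^2$ comes from the Poincar\'e residue, so $\Ric(\Omega)=0$. By smoothness and transversality, $|dP|^2\approx e^{(d-1)s}$ on $M$. The function
\[
\chi=e^{s-L}+\frac1t\int_0^t\log\frac{\omega(t')^n}{\Omega}\,dt'-nL
\]
satisfies $\ddb\chi=\widehat\omega_t$. By \eqref{bbound},
\begin{equation}\label{chi}
\left|\chi-e^{s-L}-\log\frac{\widehat\omega_t^n}{\Omega}\right|\leq C.
\end{equation}
We first show that the oscillation of $\chi$ on $\{s\leq L\}$ is $o(L)$.

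By Lemmas \ref{upper} and \ref{charts}, we have $\widehat\omega_t^n\leq Ch_t^n$. On $\{s=L\}$, we also have $h_t^n\approx t^{-n}\omega_0^n\approx t^{-\kappa}\Omega$. Since $\chi$ is plurisubharmonic, \eqref{chi} gives
\begin{equation}\label{chiup}
\chi\leq-\kappa L+C\qquad\text{on }\{s\leq L\}.
\end{equation}

For the lower bound, fix $\varepsilon\in(0,1)$. Put $p=(\kappa+\varepsilon)/n\in(0,1)$ and $\rho=e^{p(s-L)}$. Then $\ddb\rho\geq p^2\rho e^{-s}\omega_0$, so
\[
(\ddb\rho)^n\geq c_\varepsilon t^{-\kappa-\varepsilon}\,\Omega.
\]
Let $v=\rho-\chi-(\kappa+\varepsilon)L$. Using \eqref{chi} and $\rho\leq1+e^{s-L}$, we find
\[
\Delta_{\widehat\omega_t}v\geq n\left(\frac{(\ddb\rho)^n}{\widehat\omega_t^n}\right)^{1/n}-n\geq c_\varepsilon e^{v/n}-n.
\]
On a complete manifold with Ricci curvature bounded below, this inequality forces $c_\varepsilon e^{v/n}\leq n$, by the maximum principle of Cheng and Yau \cite{CY}. Hence
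\[
\chi\geq-(\kappa+\varepsilon)L-C_\varepsilon\qquad\text{on }M.
\]
Since $\varepsilon$ is arbitrary, this and \eqref{chiup} show that the oscillation is $o(L)$.

The current $\ddb(L-s)_+=\ddb\max\{s,L\}-\alpha$ is supported in $\{s\leq L\}$. Its product with $\alpha^{n-1}$ has integral zero, and its negative part is bounded by $\alpha^n$. So this product has total variation at most $2\int_X\alpha^n$. Integrating by parts,
\[
\int_M(L-s)_+\,\widehat\omega_t\wedge\alpha^{n-1}=\int_M\chi\,\ddb(L-s)_+\wedge\alpha^{n-1}=o(L).
\]
Therefore $\tr_{\omega_0}\widehat\omega_t\to0$ in $L^1_{\rm loc}(M)$.

This function is the energy density of the identity map $(M,\omega_0)\to(M,\widehat\omega_t)$, which is holomorphic and hence harmonic. We apply the small energy estimate \cite[Theorem 2.2]{Sc}. It states that if a smooth harmonic map has small enough energy on a fixed ball, then its energy density on the half ball is bounded by a constant times the energy. The constants depend on the target only through an upper bound for its curvature. The lemma follows.
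\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
It remains to derive a contradiction from Lemma \ref{shrink}.

The pairs $(X,D)$ of degree $d$ form a connected smooth family, so $M$ is diffeomorphic to $\{z_1^d+\dots+z_{n+1}^d=1\}$. It thus has the homotopy type of a bouquet of $(d-1)^n$ spheres of dimension $n$; see \cite{Mi}. The proper function $s$ has finitely many critical values. Choose $s_0$ larger than all of them, and put
\[
U=\{s<s_0\},\qquad U'=\{s\leq s_0+1\}.
\]
Both sets are homotopy equivalent to $M$. Since $n\geq2$ and $d\geq2$, they are simply connected and $H^n(U;\CC)\neq0$.

Fix $x\in U$. Proposition \ref{WY} gives $F:B\to M$ with $F(0)=x$ and $F^*\widehat\omega_t\approx\beta$. So there is $c>0$, independent of $t$, such that every path from $x$ of $\widehat\omega_t$-length less than $c$ lifts to a path from $0$ in $B_{1/2}$.

As $U'$ is compact and simply connected, there are constants $l_0\leq l_1$ with the following properties. Every point of $U'$ is joined to $x$ by a path in $U'$ of $\omega_0$-length less than $l_0$. Any two such paths with the same endpoints are homotopic through paths in $U'$ of $\omega_0$-length at most $l_1$. By Lemma \ref{shrink}, all of these paths lift when $t$ is large. Their endpoints define a continuous map $\Phi:U'\to B_{1/2}$ with $F\circ\Phi=\mathrm{id}$. This map is injective, and it is holomorphic in the interior.

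The set $\Phi(U)$ is open and connected, and $s\circ F=s_0$ on its boundary. It is therefore a component of $\{\zeta\in B:s\circ F(\zeta)<s_0\}$. Since $s\circ F$ is plurisubharmonic on the ball, $\Phi(U)$ is a pseudoconvex Runge domain in $\CC^n$. By a theorem of Serre \cite[Theorem 2.7.11]{Ho}, such a domain has no complex cohomology in degree $n$. This contradicts $H^n(U;\CC)\neq0$, so the flow is Type IIb.
\end{proof}

\section{Further Remarks}

We close with two situations in which Definition \ref{reg} is quickly verified.

\begin{enumerate}
\item \textbf{Comparable Initial Data}: Suppose that $\omega_0$ is $\Lambda$-regular at scale $t$, and let $\omega_0'$ be a closed current with $A^{-1}\omega_0\leq\omega_0'\leq A\omega_0$. Then $\omega_0'$ is $C(n,\Lambda,A)$-regular at scale $t/A$, with the same $h$ and $b$. Condition (ii) is immediate, and (i) follows from Lemma \ref{pot}. Any two K\"ahler metrics on a compact manifold are comparable, so Theorem \ref{T1} contains the independence theorem of \cite{Zh,WZ}.

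\item \textbf{Cone Singularities}: Let $(M,\omega_M)$ be a compact K\"ahler manifold. Let $\sigma_j$ be sections of Hermitian line bundles which define the components of a simple normal crossing divisor, and let $\theta_j\in(0,1)$. For a large constant $A$ and $0\leq r\leq1$, consider the usual smoothing (compare \cite{CGP})
\[
\omega^{(r)}=A\omega_M+\sum_j\ddb\big(|\sigma_j|^2+r^{1/\theta_j}\big)^{\theta_j}.
\]
The current $\omega^{(0)}$ has cone angles $2\pi\theta_j$, and its potential differs from that of $\omega^{(r)}$ by $O(r)$.

For $r>0$, let $h=\omega^{(r)}/r$. In coordinates adapted to the divisor, with $\theta_j=1$ in the remaining directions,
\[
h\approx r^{-1}\sum_j\big(|z_j|^2+r^{1/\theta_j}\big)^{\theta_j-1}|dz_j|^2.
\]
The polydiscs with radii $c\sqrt r\,(|z_j|^2+r^{1/\theta_j})^{(1-\theta_j)/2}$ therefore give charts with $F^*h\approx\beta$. The volume form
\[
\Omega=r^{-n}\prod_j\big(|\sigma_j|^2+r^{1/\theta_j}\big)^{\theta_j-1}\omega_M^n
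\]
is uniformly equivalent to $h^n$, and direct differentiation gives $\Ric(\Omega)\leq C_0h$. Taking $r=(C_0+1)t$, we see that $\omega^{(0)}$ is uniformly regular at all small scales $t$.

By item (1), the same holds for every closed current comparable to $\omega^{(0)}$. The smoothing flow of such a current exists by \cite{GZ}, and Theorem \ref{T1} shows that it satisfies $|\Rm|\leq C/t$ for small $t$.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{CGP} F. Campana, H. Guenancia and M. P\u aun, \emph{Metrics with cone singularities along normal crossing divisors and holomorphic tensor fields}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
\bibitem{CL} A. Chau and M.-C. Lee, \emph{The K\"ahler Ricci flow around complete bounded curvature K\"ahler metrics}, arXiv:1904.02233.
\bibitem{CLT} A. Chau, K.-F. Li and L.-F. Tam, \emph{Longtime existence of the K\"ahler-Ricci flow on $\CC^n$}, arXiv:1409.1906.
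\bibitem{Ch} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).
\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. 28 (1975).
\bibitem{CD} R. Conlon and A. Deruelle, \emph{Expanding K\"ahler-Ricci solitons coming out of K\"ahler cones}, J. Differential Geom. 115 (2020).
\bibitem{Fr} S. Frankel, \emph{Applications of affine geometry to geometric function theory in several complex variables, I}, Proc. Sympos. Pure Math. 52, Part 2 (1991).
\bibitem{GZ} V. Guedj and A. Zeriahi, \emph{Regularizing properties of the twisted K\"ahler-Ricci flow}, J. Reine Angew. Math. 729 (2017).
\bibitem{Ha} R. Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry II (1995).
\bibitem{Ho} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.
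\bibitem{KZ} K.-T. Kim and L. Zhang, \emph{On the uniform squeezing property of bounded convex domains in $\CC^n$}, Pacific J. Math. 282 (2016).
\bibitem{LL} B. Lambert and J. Lotay, \emph{Spacelike mean curvature flow}, J. Geom. Anal. 31 (2021).
\bibitem{LZ} J. Lott and Z. Zhang, \emph{Ricci flow on quasi-projective manifolds}, Duke Math. J. 156 (2011).
\bibitem{Mi} J. Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Studies 61, 1968.
\bibitem{NT} L. Ni and L.-F. Tam, \emph{K\"ahler-Ricci flow and the Poincar\'e-Lelong equation}, Comm. Anal. Geom. 12 (2004).
\bibitem{Pe} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem{Sc} R. Schoen, \emph{Analytic aspects of the harmonic map problem}, Seminar on Nonlinear Partial Differential Equations, MSRI Publ. 2, 1984.
\bibitem{SW} M. Sherman and B. Weinkove, \emph{Interior derivative estimates for the K\"ahler-Ricci flow}, Pacific J. Math. 257 (2012).
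\bibitem{Sh1} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).
\bibitem{Sh2} W.-X. Shi, \emph{Ricci flow and the uniformization on complete noncompact K\"ahler manifolds}, J. Differential Geom. 45 (1997).
\bibitem{ST} J. Song and G. Tian, \emph{The K\"ahler-Ricci flow on surfaces of positive Kodaira dimension}, Invent. Math. 170 (2007).
\bibitem{Ti} G. Tian, \emph{Degeneration of K\"ahler-Einstein manifolds, I}, Proc. Sympos. Pure Math. 54, Part 2 (1993).
\bibitem{TZ} G. Tian and Z. Zhang, \emph{On the K\"ahler-Ricci flow on projective manifolds of general type}, Chinese Ann. Math. Ser. B 27 (2006).
\bibitem{TY} P. Topping and H. Yin, \emph{Rate of curvature decay for the contracting cusp Ricci flow}, arXiv:1606.07877.
\bibitem{To} V. Tosatti, \emph{KAWA lecture notes on the K\"ahler-Ricci flow}, Ann. Fac. Sci. Toulouse Math. 27 (2018).
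\bibitem{ToZ} V. Tosatti and Y. G. Zhang, \emph{Infinite-time singularities of the K\"ahler-Ricci flow}, Geom. Topol. 19 (2015).
\bibitem{WZ} H. Wondo and Z. Zhang, \emph{Independence of singularity type for numerically effective K\"ahler-Ricci flows}, arXiv preprint (2023).
\bibitem{WY} D. Wu and S.-T. Yau, \emph{Invariant metrics on negatively pinched complete K\"ahler manifolds}, J. Amer. Math. Soc. 33 (2020).
\bibitem{Ye} S.-K. Yeung, \emph{Geometry of domains with the uniform squeezing property}, Adv. Math. 221 (2009).
\bibitem{Zh} Y. Zhang, \emph{Infinite-time singularity type of the K\"ahler-Ricci flow}, J. Geom. Anal. 30 (2020).
\end{thebibliography}

\end{document}
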